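# PIECEWISE FLAT FEDOSOV MANIFOLDS

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

**A.** An old way to handle a curved space is to assemble it from flat pieces. Cairns [Ca] and Whitehead [Wh] proved that a smooth manifold carries a piecewise linear (PL) structure, unique up to isomorphism. In 1961 Regge [Re] made every simplex Euclidean, and so replaced the curvature of the Levi-Civita connection by holonomy around the faces of codimension 2 (see also [C-M-S]). In 1975 Gabrielov, Gelfand and Losik [G-G-L] computed the first Pontryagin class from the stars of a triangulation.

The symplectic counterpart of a Riemannian manifold is a *Fedosov manifold* $(M,\omega,\nabla)$, where $\nabla$ is a torsion-free connection preserving the symplectic form. Gelfand, Retakh and Shubin [G-R-S] showed that its local invariants are functions of $\omega$, the curvature and its covariant derivatives. A flat $\nabla$ amounts to a Darboux atlas with affine transition maps. Such atlases are rare. They force the real Pontryagin classes to vanish, so $\mathbb{CP}^2$ has none.

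In this paper we show that every obstruction disappears once the transition maps are allowed to bend along hyperplanes.

**B.** Let $(M,\omega)$ be any closed symplectic manifold of dimension $2n$. We prove the following symplectic version of the Cairns–Whitehead theorem.

1) *$M$ has an atlas of bi-Lipschitz Darboux charts whose transition maps are piecewise linear. The charts and their differentials can be taken arbitrarily close to those of a given smooth Darboux atlas* (Theorem 3.4).

2) *The resulting PL symplectic manifold is unique up to PL symplectomorphism, and every smooth symplectomorphism is a limit of PL ones, together with its differential* (Theorem 3.5, Corollary 3.6).

3) *$M$ has a bi-Lipschitz triangulation, smooth on every open simplex, in which $\omega$ is constant on every simplex and every star embeds linearly and symplectically in $\mathbb R^{2n}$* (Theorem 4.2).

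4) *The parallel transport of any symplectic connection on $M$ can be approximated by that of connections which are flat outside the codimension 2 skeleton of such a triangulation* (Theorem 5.2).

We also prove that every closed Lagrangian submanifold of $\mathbb R^{2n}$ is a limit of Lagrangian polyhedra, together with its tangent planes (Theorem 3.8).

A Regge metric only approximates the given metric. In 1) and 3) the form $\omega$ is reproduced exactly.

**C.** The closest earlier work known to us is that of Bertelson and Distexhe [B-D]. They defined PL symplectic manifolds by means of piecewise constant forms, and proved that a smooth symplectic form can be $C^0$-approximated by such forms and that its volume form can be triangulated. They left open whether the symplectic form itself can be triangulated. Their approximating manifolds are not shown to be isomorphic to $(M,\omega)$, or to have PL Darboux charts.

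Gratza [Gr] obtained $C^0$-approximations of Hamiltonian maps of $\mathbb R^{2n}$ by PL symplectic maps. Polyhedral approximation of isotropic 2-tori is due to Jauberteau, Rollin and Tapie [J-R-T] and Rollin [Ro], with a $C^1$ version by Etourneau [Et]. Piecewise constant symplectic forms also occur on the polyhedral Kähler manifolds of Panov [Pa].

In [B-D] a triangulation is required to be smooth on every *closed* simplex. We do not settle the question in that form: our triangulations are only Lipschitz at the boundary of a simplex. Proposition 5.3 shows that the stronger requirement has a different character. Unless some edge star is a flexible polyhedron, it makes $M$ homeomorphic to a flat Fedosov manifold.

**D.** Linear interpolation of a symplectic map is not symplectic, and the equations for correcting it are nonlinear and overdetermined. Poincaré's generating function (see [We]) removes the nonlinearity. A symplectic map near the identity is PL exactly when its generating function is $C^1$ and piecewise quadratic. We call such functions *splines*. Zehnder [Ze] used generating functions, chart by chart, to smooth symplectic maps, and in Sect. 3 we follow his scheme in the opposite direction.

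The scheme needs cut-off functions, and a spline multiplied by a cut-off function is not a spline. Sects. 1 and 2 overcome this. In Sect. 1 we prove that, in every dimension, splines can be cut off and decomposed if new walls are allowed. In Sect. 2 we do this with control of the second derivatives, by a bound that does not depend on the number or the position of the old walls.

The operations we use are classical: integration along a direction and coning, which produce box and simplex splines [B-H-R], a reflection in the manner of Hestenes [He], and quasi-interpolation. Constructions of quadratic splines by subdivision in dimensions 2 and 3 go back to Powell and Sabin [P-S] and Worsey and Piper [W-P].

## 1. Quadratic splines.

We use the standard facts of PL topology [Hu], [R-S]. A continuous map is PL if and only if its graph is locally a polyhedron. Compositions and inverses of PL homeomorphisms are PL. Finitely many PL maps on a compact polyhedron are affine on the simplices of a common triangulation, which can be taken arbitrarily fine.

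A *wall* of a $d$-dimensional triangulation is a simplex of dimension $d-1$. "Near $X$" means "on some neighborhood of $X$".

**Definition 1.1.** A *spline* on an open subset of $\mathbb R^d$ is a $C^1$ function whose gradient is PL.

Equivalently, it is a $C^1$ function which is a polynomial of degree $\le 2$ on each cell of a locally finite polyhedral subdivision. We call such a subdivision *adapted* to the spline. Splines form a vector space, and their restrictions to affine subspaces are splines.

**Lemma 1.2.** *Let $f$ be a continuous function on $\mathbb R^d$, supported in a cube and affine on the simplices of a triangulation of this cube. Let $v\ne0$ be a vector parallel to no wall. Then*
$$I_vf(x)=\int_0^\infty f(x-sv)\,ds$$
*is a spline, and $\partial_vI_vf=f$.*

**Proof.** Every line parallel to $v$ meets the walls in a finite set. So for each $x$ and all but finitely many $s$, the function $f$ is affine near $x-sv$. By dominated convergence $I_vf$ has the continuous gradient $\int_0^\infty\nabla f(x-sv)\,ds$.

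Project along $v$ to a hyperplane. Subdivide the hyperplane so that, over each open cell, the walls are graphs of affine functions, any two of them disjoint or equal. Between two consecutive graphs $I_vf$ is a sum of integrals of affine functions between affine limits. Hence it is quadratic there. $\square$

**Lemma 1.3.** *Let $g$ be a spline on $\mathbb R^{d-1}$ with compact support in an open ball $D$, and let $r>0$. There is a spline $\hat g(x',t)$ on $\mathbb R^{d-1}\times\mathbb R$, supported in $D\times\mathbb R$, which equals $g(x')$ for $t\le0$ and vanishes for $t\ge r$.*

**Proof.** Put the origin at the center of $D$. For $\lambda>0$ and $t\ge0$ let $s=1-\lambda t$ and
$$g_\lambda(x',t)=s^2g(x'/s)\quad(s>0),\qquad g_\lambda(x',t)=0\quad(s\le0).$$
This function is quadratic on the cones over the cells of $g$, and it is supported in the cone over $D$. Its gradient is $O(s)$, so it is $C^1$ at the vertex of the cone as well. At $t=0$ we have
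$$g_\lambda=g,\qquad \partial_tg_\lambda=-\lambda\,(2g-x'\cdot\nabla g).$$
Hence $2g_\lambda-g_{2\lambda}$ has the value $g$ and zero normal derivative at $t=0$. Take it for $\hat g$ on $t\ge0$, with $\lambda=1/r$. $\square$

**Theorem 1.4.** *Let $F$ be a compactly supported spline on $\mathbb R^d$, and let $\{U_\alpha\}$ be an open cover of $\operatorname{supp}F$. Then $F$ is a finite sum of splines, each with compact support in some $U_\alpha$.*

**Proof.** We use induction on $d$, the case $d=0$ being trivial. Let $t$ be one of the coordinates, $c\in\mathbb R$ and $r>0$. We first construct a spline $F^c$ such that
$$F^c=F\ \text{ for } t\le c-r,\qquad F^c=0\ \text{ for } t\ge c+2r, \tag{1.1}$$
and $\operatorname{supp}F^c$ lies within distance $10r$ of $\operatorname{supp}F$. We may assume $c=0$.

Triangulate a cube containing $\operatorname{supp}F$ by simplices of diameter $<r$, adapted to $F$. Choose $v$ parallel to no wall, with $t(v)=1$ and $|v|\le2$. Write points as $x'+tv$ with $t(x')=0$.

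The function $f=\partial_vF$ is continuous and affine on each simplex. Let $\tilde f$ be the function, affine on each simplex, which agrees with $f$ at the vertices with $t\le0$ and vanishes at the other vertices. Then $\tilde f=f$ for $t\le-r$, $\tilde f=0$ for $t\ge r$, and $\operatorname{supp}\tilde f\subset\operatorname{supp}F$.

By Lemma 1.2, $F_1=I_v\tilde f$ is a spline. It equals $F$ for $t\le-r$. For $t\ge r$ it equals a spline $g(x')$. For $t\ge-r$ it vanishes unless $x'$ belongs to the compact set
$$X=\{x':\ x'+sv\in\operatorname{supp}F\ \text{ for some } |s|\le r\}.$$
By the induction hypothesis, $g=\sum g_j$, where each $g_j$ is supported in a ball of radius $r$ centered in $X$. Define $F^0=F_1$ for $t\le r$, and $F^0=\sum\hat g_j(x',t-r)$ for $t\ge r$, with $\hat g_j$ from Lemma 1.3. This spline has the required properties.

We may take $F^c=0$ for very negative $c$ and $F^c=F$ for very large $c$. Then $F=\sum_j(F^{(j+1)r}-F^{jr})$ is a finite sum of splines, each supported in a slab of width $4r$ and within $10r$ of $\operatorname{supp}F$.

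Repeat this for each summand with the second coordinate, and so on. We obtain summands whose supports have diameter $O(r)$ and lie within $O(r)$ of $\operatorname{supp}F$. For small $r$ each support lies in some $U_\alpha$. $\square$

**Corollary 1.5.** *Let $F$ be a spline defined near a compact set $X\subset\mathbb R^d$. There is a compactly supported spline on $\mathbb R^d$ which equals $F$ near $X$.*

**Proof.** First let $X$ be a point $p$, and use induction on $d$. Take a fine triangulation, adapted to $F$, of a small cube around $p$. Choose $v$ parallel to no wall, and coordinates $(x',t)$ with $\partial_t=\partial_v$. Let $\tilde f$ be obtained from $\partial_vF$ by replacing its values at the boundary vertices of the cube by zero.

Near $p$ the spline $F-I_v\tilde f$ does not depend on $t$. By induction it equals a compactly supported spline $g(x')$ there. The spline $I_v\tilde f+g(x')$ equals $F$ near $p$, vanishes for large $|x'|$, and is independent of $t$ for $t\ll0$ and for $t\gg0$. Close both ends by Lemma 1.3.

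In general $X$ is therefore a finite union of compact sets for which the statement holds, and it suffices to treat a union $X_1\cup X_2$. Let $G_a$ be compactly supported and equal to $F$ near $X_a$, $a=1,2$. The support of $G_2-G_1$ misses $X_1\cap X_2$. By Theorem 1.4, $G_2-G_1=R_1+R_2$ with $\operatorname{supp}R_a\cap X_a=\emptyset$. The spline $G_1+R_1=G_2-R_2$ equals $F$ near $X_1\cup X_2$. $\square$

## 2. Approximation by splines.

The constructions of Sect. 1 give no useful bound for second derivatives. We obtain one by applying them on a very small scale, where only finitely many configurations occur. For a function with Lipschitz gradient put
$$\|F\|=\sup|F|+\sup|F'|+\operatorname{ess\,sup}|F''|.$$

Fix a finite set $\Sigma$ of $d$-simplices. Let $L$ be a triangulation of a cube in which every $d$-simplex is a translate of a member of $\Sigma$. Call a simplex $\tau$ *inner* if it misses the boundary of the cube. For such $\tau$ we use the following notation:

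- $N(\tau)$ is the union of the closed simplices meeting $\tau$;
- $\operatorname{st}\tau$ is the union of the interiors of the simplices containing $\tau$;
- $E_\tau$ is the finite-dimensional space of $C^1$ functions on the interior of $N(\tau)$ which are quadratic on each simplex.

**Lemma 2.1.** *There are linear maps $\pi_\tau$ from $E_\tau$ to the splines with compact support in $\operatorname{st}\tau$ such that, for $e\in E_\tau$,*
$$\sum_{\tau'\subset\tau}\pi_{\tau'}e=e\quad\text{near }\tau, \tag{2.1}$$
$$\|\pi_\tau e\|\le C\sup_{N(\tau)}|e|. \tag{2.2}$$
*The sum in (2.1) is over all faces of $\tau$, including $\tau$. The constant $C$ depends only on $\Sigma$.*

**Proof.** We use induction on $\dim\tau$. Note that $\operatorname{st}\tau'$ meets a closed simplex $\tau''$ only if $\tau'\subset\tau''$. So by (2.1) for the proper faces of $\tau$, the spline
$$R=e-\sum_{\tau'\subsetneq\tau}\pi_{\tau'}e$$
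vanishes near $\partial\tau$.

By Corollary 1.5 there is a compactly supported spline equal to $R$ near $\tau$. Its support is covered by the open sets $\operatorname{st}\tau$ and $\mathbb R^d\setminus\tau$. Decompose it by Theorem 1.4, and let $\pi_\tau e$ be the sum of the terms supported in $\operatorname{st}\tau$. Doing this for a basis of $E_\tau$ and extending linearly, we get (2.1).

Up to translation there are only finitely many triangulated pairs $(N(\tau),\tau)$, for all $L$ together. Each pair determines the corresponding pairs for the faces of $\tau$. So we can make the choices once for each type and translate them. Then (2.2) holds because there are finitely many maps and their domains are finite-dimensional. $\square$

**Proposition 2.2.** *Let $F$ be a compactly supported spline on $\mathbb R^d$, and let $\chi,u\in C_c^\infty(\mathbb R^d)$. For $\delta=1/m$, $m$ a large integer, there are splines $G_\delta$ with*
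$$\|G_\delta-(\chi F+u)\|=O(\delta).$$
*Moreover, if $\chi=1$ and $u=0$ near a compact set $X$, then $G_\delta=F$ near $X$ for small $\delta$.*

**Proof.** Take a triangulation $T$, adapted to $F$, of a cube whose interior contains all the supports. Let $T_m$ be its $m$-th edgewise subdivision [Fr], [E-G]. We need only the fact that every $d$-simplex of $T_m$ is a translate of $\delta\sigma$, where $\sigma$ runs over a finite set independent of $m$. Rescaling Lemma 2.1, we obtain operators $\pi_\tau$ for $T_m$ with
$$|(\pi_\tau e)^{(j)}|\le C\delta^{-j}\sup_{N(\tau)}|e|,\qquad j=0,1,2. \tag{2.3}$$

Choose a point $x_\tau$ in each $\tau$. Let $\ell_\tau$ be the first order Taylor polynomial of $F$ at $x_\tau$. Let $q_\tau$ be the second order Taylor polynomial at $x_\tau$ of the smooth function $(\chi-\chi(x_\tau))\ell_\tau+u$. Put
$$e_\tau=\chi(x_\tau)F+q_\tau .$$
This is a spline to which $T_m$ is adapted. The difference $\chi F+u-e_\tau$ is the sum of a Taylor remainder and of $(\chi-\chi(x_\tau))(F-\ell_\tau)$. Since $F''$ is bounded, at distance $O(\delta)$ from $x_\tau$ we have
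$$(\chi F+u-e_\tau)^{(j)}=O(\delta^{3-j}),\qquad j=0,1,2, \tag{2.4}$$
uniformly in $\tau$.

Define $G_\delta=\sum\pi_\tau e_\tau$, the sum over the inner simplices. Near the boundary of the cube both $G_\delta$ and $\chi F+u$ vanish. On an inner $d$-simplex $\sigma$ only the faces of $\sigma$ contribute, and (2.1) gives
$$G_\delta-e_\sigma=\sum_{\tau\subset\sigma}\pi_\tau(e_\tau-e_\sigma).$$
By (2.4), $e_\tau-e_\sigma=O(\delta^3)$ on $N(\tau)$. Now (2.3) and (2.4) give the estimate.

Near $X$ we have $e_\tau=F$ for small $\delta$, so there $G_\delta=F$ by (2.1). $\square$

**Theorem 2.3.** *Let $F$ be a function with locally Lipschitz gradient on an open set $\Omega\subset\mathbb R^d$. Suppose that $|F''-S|\le\varepsilon$ almost everywhere, where $S$ is a continuous matrix function. Let $A$ be closed in $\Omega$, let $B\subset\Omega$ be compact, and let $N\subset\Omega$ be an open neighborhood of $B$. Assume that $F$ is a spline near $A\cap B$.*

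*Then $B$ has a neighborhood $B'$ such that for every $\eta>0$ there is a function $G$ with locally Lipschitz gradient and the following properties:*

(a) *$G=F$ near $A$ and outside a compact subset of $N$;*

(b) *$G$ is a spline on $B'$;*

(c) *$|G-F|+|G'-F'|\le\eta$, and $|G''-S|\le\varepsilon+\eta$ almost everywhere.*

**Proof.** All cut-off functions below take values in $[0,1]$. Choose $\chi_1\in C_c^\infty(N)$ equal to 1 on an open set $B'\supset B$, with support so close to $B$ that $F$ is a spline near $X=A\cap\operatorname{supp}\chi_1$.

By Corollary 1.5 there is a compactly supported spline $F_0$ equal to $F$ on a neighborhood $W\subset\Omega$ of $X$. Choose $\chi\in C_c^\infty(W)$ equal to 1 near $X$, and $\chi_2\in C_c^\infty(\Omega)$ equal to 1 near $\operatorname{supp}\chi_1$. Let $F_s$ be the mollification of $F$ at scale $s$.

Apply Proposition 2.2 to $F_0$, $\chi$ and $u=\chi_2(1-\chi)F_s$, and put
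$$G=F+\chi_1(G_\delta-F).$$
For small $\delta$ this satisfies (a) and (b). As $\delta\to0$, the function $G-F$ converges in the norm $\|\cdot\|$ to $\theta\,(F_s-F)$, where $\theta=\chi_1(1-\chi)$.

As $s\to0$, we have $F_s\to F$ in $C^1$ and $|F_s''-S|\le\varepsilon+o(1)$ on $\operatorname{supp}\theta$. Therefore
$$\big(F+\theta(F_s-F)\big)''=(1-\theta)F''+\theta F_s''+o(1)$$
is within $\varepsilon+o(1)$ of $S$. Choosing first $s$ and then $\delta$, we get (c). $\square$

**Remark 2.4.** The bound (c) involves neither the walls of $F$ nor the size of the neighborhood on which $F$ is a spline. This is what allows us to iterate.

## 3. Darboux atlases with piecewise linear transition maps.

**A.** Let $V=\mathbb R^{2n}$ with the standard form $\omega_0(u,v)=\langle Ju,v\rangle$. A locally bi-Lipschitz map between symplectic manifolds of equal dimension is called *symplectic* if its differential preserves the forms almost everywhere. Such maps preserve null sets, so the chain rule holds for them almost everywhere.

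For locally Lipschitz maps we write $g^k\to g$ if $g^k$ and $dg^k$ converge in $L^\infty$ on compact sets, in smooth coordinates. On a closed ball this implies that the Lipschitz constant of $g^k-g$ tends to zero. The limit will always be smooth. Convergence to diffeomorphisms is then preserved by composition and inversion.

Let $F$ be a function with Lipschitz gradient on an open ball $\Omega\subset V$, with $|F''|\le1$. The maps
$$a^F_\pm(y)=y\pm\tfrac12J\nabla F(y)$$
are bi-Lipschitz embeddings of $\Omega$. Put $g_F=a^F_+\circ(a^F_-)^{-1}$. Then almost everywhere
$$dg_F(a^F_-(y))=(1+Y)(1-Y)^{-1},\qquad Y=\tfrac12JF''(y). \tag{3.1}$$

**Lemma 3.1.** (i) *The map $g_F$ is symplectic. It is PL (respectively smooth) near $a^F_-(y)$ if and only if $F$ is a spline (respectively smooth) near $y$.*

(ii) *Let $g$ be a symplectic map of a ball $D$ into $V$ with $|dg-1|\le1/4$, and let $m=(\mathrm{id}+g)/2$. For every ball $\Omega\subset m(D)$ there is $F$ on $\Omega$, with $|F''|\le1/2$, such that $a^F_-=m^{-1}$ and $g=g_F$ on $m^{-1}(\Omega)$.*

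(iii) *If $|G''|\le1$ and $\nabla G=\nabla F$ outside a set $O$ with compact closure in $\Omega$, then $a^G_\pm(O)=a^F_\pm(O)$ and $a^G_\pm(\Omega)=a^F_\pm(\Omega)$.*

**Proof.** The Cayley transform $(1+Y)(1-Y)^{-1}$ is symplectic exactly when $J^{-1}Y$ is symmetric. The graph of $g_F$ is the image of the graph of $\nabla F$ under a linear isomorphism. This gives (i).

In (ii) the map $m$ is a bi-Lipschitz embedding. The Lipschitz field $J^{-1}(g-\mathrm{id})\circ m^{-1}$ has differential $2J^{-1}(dg-1)(dg+1)^{-1}$. This matrix is symmetric and has norm $\le2/7$. So the field is a gradient on $\Omega$.

For (iii), extend $a^G_\pm\circ(a^F_\pm)^{-1}$ by the identity outside $a^F_\pm(\Omega)$. We get a continuous map of $V$ which is the identity outside a compact set, and is therefore onto. Hence $a^F_\pm(\Omega)\subset a^G_\pm(\Omega)$, and by symmetry these sets are equal. Since the two embeddings agree outside $O$, the images of $O$ are equal too. $\square$

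**Definition 3.2.** A *Darboux chart* is a locally bi-Lipschitz symplectic embedding of an open subset of $M$ into $V$. Two charts $\varphi,\psi$ are *compatible at $x$* if $\psi\circ\varphi^{-1}$ is PL near $\varphi(x)$.

Let $B_i\subset U_i$, $i=1,\dots,p$, be compact and open sets, with the interiors of the $B_i$ covering $M$. A *PL Darboux atlas* is a family of Darboux charts $\varphi_i:U_i\to V$ such that $\varphi_i$ and $\varphi_j$ are compatible at all points of $B_i\cap B_j$.

An *approximating sequence* is a sequence of such atlases $(\varphi_i^k)$, with fixed $U_i$ and $B_i$, in which each $\varphi_i^k$ converges to a smooth Darboux chart.

Compatibility at a point is an equivalence relation, and it is an open condition on the point. A PL Darboux atlas, restricted to the interiors of the $B_i$, makes $M$ a PL manifold with PL symplectic transition maps.

**Proposition 3.3.** *Let $\varphi^k\to\varphi$ and $\psi^k\to\psi$ be Darboux charts on $U$, with smooth limits. Let $A$ be closed in $U$ and let $B\subset U$ be compact. Suppose that $\varphi^k$ and $\psi^k$ are compatible at the points of $A\cap B$. Then for large $k$ there are Darboux charts $\tilde\psi^k\to\psi$, with the same images as $\psi^k$, such that*

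(a) *$\tilde\psi^k=\psi^k$ near $A$ and outside a fixed compact subset of $U$;*

(b) *$\tilde\psi^k$ is compatible with $\varphi^k$ at all points of $B$.*

**Proof.** If $B=B_1\cup B_2$, we may apply the statement first to $(A,B_1)$ and then to $(A\cup B_1,B_2)$. So we may assume that $B$ lies in a small neighborhood of a point $x_0$, whose size depends only on $\varphi$ and $\psi$. Composing with fixed affine symplectic maps, we may also assume that $\varphi(x_0)=\psi(x_0)=0$ and $d\varphi(x_0)=d\psi(x_0)$.

For large $k$, Lemma 3.1(ii) applies to $\psi^k\circ(\varphi^k)^{-1}$ on a fixed ball around 0. Put $\mu^k=(\varphi^k+\psi^k)/2$. We obtain a fixed ball $\Omega$ around 0, neighborhoods $W^k$ of $x_0$ mapped homeomorphically onto $\Omega$ by $\mu^k$, and functions $F^k$ on $\Omega$ such that
$$\varphi^k=a_-^{F^k}\circ\mu^k,\qquad \psi^k=a_+^{F^k}\circ\mu^k\qquad\text{on }W^k.$$
The limit charts give a smooth function $F$ in the same way. By (3.1), $(F^k)''\to F''$ in $L^\infty$. Since $B$ is small, we may assume that $B\subset W^k$ and $\mu^k(B)\subset\frac12\Omega$.

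By Lemma 3.1(i), $F^k$ is a spline near $\mu^k(A\cap B)$. Apply Theorem 2.3 to $F^k$, with $S=F''$, the sets $\mu^k(A\cap W^k)$ and $\mu^k(B)$, and $N=\frac12\Omega$. Take $\eta\le1/k$, and so small that the $\eta$-neighborhood of $\mu^k(B)$ lies in $B'$. Let $G^k$ be the resulting function. Then $(G^k)''\to F''$ in $L^\infty$, so $|(G^k)''|\le1$ for large $k$. Put
$$\tilde\psi^k=g_{G^k}\circ\varphi^k\ \text{ on }W^k,\qquad \tilde\psi^k=\psi^k\ \text{ elsewhere.}$$

By Lemma 3.1(iii) this is well defined and is an embedding with the same image as $\psi^k$. If $G^k=F^k$ near $\mu^k(x)$, then $\tilde\psi^k=\psi^k$ near $x$. This gives (a).

For $x\in B$, the point $(a_-^{G^k})^{-1}\varphi^k(x)$ is within $\eta$ of $\mu^k(x)$, so $G^k$ is a spline near it. This gives (b). Finally, $\tilde\psi^k\to\psi$ by (3.1). $\square$

**B.** We can now prove existence and uniqueness.

**Theorem 3.4.** *Let $M$ be a closed symplectic manifold. Let $\varphi_i:U_i\to V$, $i=1,\dots,p$, be smooth Darboux charts, and let $B_i\subset U_i$ be compact sets whose interiors cover $M$. Then there are PL Darboux atlases $(\varphi_i^k)$ with $\varphi_i^k\to\varphi_i$.*

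**Proof.** Start with $\varphi_i^k=\varphi_i$. Go through the pairs $i<j$, ordered first by $j$ and then by $i$. At the step $(i,j)$ we change $\varphi_j^k$ by Proposition 3.3, applied to $\varphi_i^k$ and $\varphi_j^k$ with
$$U=U_i\cap U_j,\qquad B=B_i\cap B_j,\qquad A=U\cap B_j\cap(B_1\cup\dots\cup B_{i-1}).$$

A point of $A\cap B$ lies in $B_l\cap B_i\cap B_j$ for some $l<i$. The pairs $(l,i)$ and $(l,j)$ have already been treated, so $\varphi_i^k$ and $\varphi_j^k$ are compatible at this point. Thus the proposition applies. By (a), the compatibilities obtained earlier are preserved. There are finitely many steps, and each discards finitely many $k$. $\square$

**Theorem 3.5.** *Let $f:M\to M'$ be a smooth symplectomorphism of closed manifolds, each equipped with an approximating sequence. For large $k$ there are bi-Lipschitz symplectic homeomorphisms $f^k\to f$ which are PL with respect to the $k$-th atlases.*

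**Proof.** Denote the atlases by $(\varphi_i^k,B_i)$ and $(\psi_j^k,B'_j)$. Cover $M$ by finitely many compact sets $C_a$. Choose them so that $C_a$ has an open neighborhood $U^a$ whose closure lies in $\operatorname{int}B_i\cap f^{-1}(\operatorname{int}B'_j)$, for some $i,j$ depending on $a$.

Start with $f^k=f$, and suppose that $f^k$ is already PL near $C_1\cup\dots\cup C_{a-1}$. Apply Proposition 3.3 on $U^a$ to the charts $\varphi_i^k$ and $\psi_j^k\circ f^k$, with $B=C_a$ and $A=U^a\cap(C_1\cup\dots\cup C_{a-1})$. On $U^a$ replace $f^k$ by the new chart followed by $(\psi_j^k)^{-1}$.

The image of $U^a$ is unchanged, so $f^k$ remains a homeomorphism. It is now PL near $C_1\cup\dots\cup C_a$, and it still converges to $f$. $\square$

**Corollary 3.6.** *All terms of an approximating sequence, except finitely many, are PL symplectomorphic to each other. Their isomorphism class depends only on the symplectomorphism class of $(M,\omega)$.*

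**Proof.** If the first statement failed, there would be two subsequences whose corresponding terms are never isomorphic. This contradicts Theorem 3.5 for $f=\mathrm{id}$. The second statement follows from the same theorem. $\square$

**Example 3.7.** On a closed flat Fedosov manifold, for instance the standard torus $T^{2n}$, we may take the constant sequence of affine atlases. So every symplectomorphism of such a manifold is a limit of PL symplectomorphisms, with uniform convergence of differentials.

**C.** The same method applies to Lagrangian submanifolds.

**Theorem 3.8.** *Let $\iota:\Lambda\to V$ be a smooth Lagrangian embedding of a closed $n$-manifold. There are bi-Lipschitz embeddings $\iota^k\to\iota$ whose images are finite polyhedra made of Lagrangian simplices.*

**Proof.** Start with $\iota^k=\iota$. We keep the conditions $\iota^k\to\iota$ and $(\iota^k)^*\omega_0=0$ almost everywhere. In particular, $\iota^k$ remains an embedding for large $k$.

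Near a point of $\Lambda$, choose linear symplectic coordinates $V=\mathbb R^n\times\mathbb R^n$ in which the tangent plane of $\iota$ is the first factor. Then $\iota^k=(\mu^k,Z^k\circ\mu^k)$, where $\mu^k$ is bi-Lipschitz and $Z^k$ is a Lipschitz map on a fixed ball. The differential of $Z^k$ is symmetric, so $Z^k=\nabla F^k$. The matrices $(F^k)''$ converge in $L^\infty$ to a smooth limit. The image is polyhedral near $\iota^k(x)$ exactly when $F^k$ is a spline near $\mu^k(x)$.

Cover $\Lambda$ by finitely many compact sets $C_a$, each inside such a patch. For $a=1,2,\dots$ replace $F^k$ by the function $G^k$ of Theorem 2.3, keeping $\mu^k$. Here $B$ is the $\mu^k$-image of $C_a$, $A$ is the $\mu^k$-image of the part of $C_1\cup\dots\cup C_{a-1}$ in the patch, and $\eta=1/k$. At the end the image is compact and locally polyhedral. $\square$

## 4. Symplectic triangulations.

A PL Darboux atlas gives a triangulation at once. One more use of generating functions makes it smooth on the open simplices. The following lemma is the usual mollification with variable radius.

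**Lemma 4.1.** *Let $F$ have Lipschitz gradient on a ball $\Omega$, with $|F''|\le\varepsilon$, $\varepsilon>0$. Let $O$ be an open set with compact closure in $\Omega$. There is a function $G$ with Lipschitz gradient and $|G''|\le2\varepsilon$, which is smooth on $O$ and satisfies $\nabla G=\nabla F$ outside $O$.*

**Proof.** Take a locally finite partition of unity $\rho_a$ on $O$, with compact supports. Put $H=\sum\rho_a(F_a-F)$, where $F_a$ is a mollification of $F$. Choose each $F_a$ so close to $F$ in $C^1$ that on $O$
$$|H|+|H'|\le\operatorname{dist}(\cdot,\partial O)^2,\qquad \sum_a\big(|\rho_a''|\,|F_a-F|+2|\rho_a'|\,|F_a'-F'|\big)\le\varepsilon .$$
Then $G=F+H=\sum\rho_aF_a$ is smooth on $O$, and $|G''|\le2\varepsilon$ there. Extended by zero, $H$ is $C^1$ with Lipschitz gradient, and $H''=0$ almost everywhere outside $O$. $\square$

**Theorem 4.2.** *For every closed symplectic manifold there are a finite simplicial complex $K$ and a bi-Lipschitz homeomorphism $h:|K|\to M$ with the following properties:*

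(a) *the restriction of $h$ to each open simplex is a smooth embedding;*

(b) *on each open simplex the form $h^*\omega$ has constant coefficients;*

(c) *the closed star of each vertex has an embedding into $V$ which is affine on each simplex and pulls $\omega_0$ back to these constant forms.*

*The embeddings in* (c) *can be taken to be $\varphi_i^k\circ h$, where $(\varphi_i^k)$ is any sufficiently late term of a suitable approximating sequence with prescribed smooth limit charts.*

**Proof.** Take a sequence from Theorem 3.4, and compact sets $C_i\subset\operatorname{int}B_i$ whose interiors cover $M$. A compact PL manifold has a triangulation compatible with its charts [Hu]. So for each $k$ there is a triangulation $h:|K|\to M$, with simplices of diameter $<1/k$ in $M$, such that $\varphi_i^k\circ h$ is affine on every simplex whose image meets $C_i$. The map $h$ is bi-Lipschitz.

We shall replace $h$ by $\theta\circ h$ and $\varphi_i^k$ by $\varphi_i^k\circ\theta^{-1}$, where $\theta$ is a bi-Lipschitz symplectic homeomorphism of $M$ converging to the identity as $k\to\infty$. This does not change the maps $\varphi_i^k\circ h$. After a slight shrinking of $U_i$ and $B_i$ we again have an approximating sequence.

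For a simplex $\tau$ let $O_\tau$ be the open star of its barycenter in the barycentric subdivision. This set contains the interior of $\tau$ and meets no simplex of smaller dimension. The sets $O_\tau$ for simplices of the same dimension are disjoint. We treat the dimensions $j=1,\dots,2n$ in turn.

Let $\dim\tau=j$ and $W=h(O_\tau)$. Choose $i$ such that $\varphi_i^k\circ h$ is affine on the simplices containing $\tau$. The maps $u=\varphi_i^k\circ\varphi_i^{-1}$ converge to the identity, and $W$ is small. So by Lemma 3.1(ii), $u=g_F$ on a neighborhood of the closure of $\varphi_i(W)$, where $|F''|\le\varepsilon_k$ and $\varepsilon_k\to0$ independently of $\tau$.

Apply Lemma 4.1 with $O=(a_-^F)^{-1}\varphi_i(W)$. By Lemma 3.1, $g_G$ agrees with $u$ outside $\varphi_i(W)$, and it is a smooth symplectomorphism of $\varphi_i(W)$ onto $\varphi_i^k(W)$. Put
$$\theta=\varphi_i^{-1}\circ g_G^{-1}\circ\varphi_i^k\quad\text{on }W.$$
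This map extends by the identity to a bi-Lipschitz symplectic homeomorphism of $M$, with differential within $O(\varepsilon_k)$ of the identity. The sets $W$ are disjoint, so we can do this for all $j$-simplices at once, with the same bound.

On the interior of $\tau$, the new map $h$ is an affine embedding into $V$ followed by the smooth symplectic map $\varphi_i^{-1}\circ g_G^{-1}$. This gives (a) and (b) for $\tau$, with the constant form $(\varphi_i^k\circ h)^*\omega_0$. The later steps do not change $h$ on $\tau$. So after the step $j=2n$ all three properties hold. $\square$

**Remark 4.3.** A constant 2-form on a simplex is determined by its integrals over the triangles. Thus the PL symplectic manifold of Corollary 3.6 is described by a finite complex and one real simplicial 2-cocycle.

## 5. Piecewise flat connections.

**A.** Let $(K,h)$ be as in Theorem 4.2. Let $K^\circ$ be the complement in $|K|$ of the skeleton of dimension $2n-2$.

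An *unfolding* of a wall is an embedding into $V$ of the two adjacent $2n$-simplices, affine and symplectic on each, taken up to affine symplectic maps of $V$. Unfoldings exist by Theorem 4.2(c). Two of them differ on one side of the wall by a transvection $x\mapsto x+c\,\xi(x)J\nabla\xi$, where $\xi=0$ is an affine equation of the wall.

**Definition 5.1.** A *piecewise flat symplectic connection* on $M$ is a triangulation as in Theorem 4.2 together with an unfolding of every wall.

The unfoldings form an atlas on $K^\circ$ with affine symplectic transition maps, so $K^\circ$ is a flat Fedosov manifold. The curvature is replaced by the holonomy around a face of codimension 2, which is an affine symplectic map fixing that face pointwise.

Call a path $c$ in $M$ *admissible* if it lies in $h(K^\circ)$ and its ends lie in open $2n$-simplices. Such a path has a parallel transport $T_{c(0)}M\to T_{c(1)}M$. Admissible paths are dense among smooth paths, because $h$ is Lipschitz and the removed skeleton has codimension 2.

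We measure norms with a fixed Riemannian metric.

**Theorem 5.2.** *Let $(M,\omega,\nabla)$ be a closed Fedosov manifold, let $c_1,\dots,c_r$ be smooth paths, and let $\varepsilon>0$. There is a piecewise flat symplectic connection on $(M,\omega)$ with the following property. Along every admissible path sufficiently $C^1$-close to one of the $c_a$, its parallel transport differs from that of $\nabla$ by less than $\varepsilon$.*

**Proof.** In Darboux coordinates the symbols $\Gamma_{ijk}$ of $\nabla$ are symmetric in all three indices [G-R-S, Sect. 1]. The flow of a suitable cubic Hamiltonian therefore makes them vanish at a given point.

So for any $\delta>0$ we can cover $M$ by the interiors of finitely many sets $P_i=\varphi_i^{-1}(Q_i)$ with the following properties. Each $Q_i$ is a closed cube, and $\varphi_i$ is a smooth Darboux chart whose flat connection differs from $\nabla$ by less than $\delta$ on $P_i$. By Sard's theorem we can move the cubes slightly so that the paths $c_a$ cross the boundaries $\partial P_i$ transversally, at interior points of facets, one at a time, and not at their ends.

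Along $c_a$ use at each moment the flat connection of the first $P_i$ containing the point. The resulting transport $\Pi_a$ solves a linear equation whose coefficients are within $\delta|\dot c_a|$ of those for $\nabla$. By Gronwall's inequality it differs from the transport of $\nabla$ by $O(\delta)$. Fix $\delta$ so that this is less than $\varepsilon/2$.

Apply Theorem 4.2 to the charts $\varphi_i$, with $P_i\subset\operatorname{int}C_i$ in the notation of its proof. We can choose the triangulation so that the sets $P_i^k=(\varphi_i^k)^{-1}(Q_i)$ are subcomplexes. For large $k$ they cover $M$. Unfold each wall by $\varphi_i^k$, where $i$ is the first index for which $P_i^k$ contains the wall.

The Lipschitz constant of $\varphi_i^k-\varphi_i$ tends to zero. So for large $k$, and for $c$ close to $c_a$, the relevant coordinate of $\varphi_i^k\circ c$ is strictly monotone near each crossing. Hence $c$ crosses the sets $\partial P_i^k$ in the same order as $c_a$ crosses the $\partial P_i$, once for each crossing.

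If $c$ is admissible, each crossing takes place at an interior point of a wall. We can switch charts at a nearby point of $c$ which lies outside the cube being crossed, and hence in an open $2n$-simplex. So the transport along $c$ is a product of a fixed number of maps
$$d\varphi_i^k(x')^{-1}\,d\varphi_i^k(x),$$
where $x$ and $x'$ lie in open $2n$-simplices, close to consecutive switching points or ends of $c_a$. On these simplices $d\varphi_i^k$ is continuous and uniformly close to $d\varphi_i$. So the product tends to $\Pi_a$ as $k\to\infty$ and $c\to c_a$. $\square$

**B.** Finally, we explain what happens if $h$ is required to be differentiable up to the boundary of each simplex. Let $h:|K|\to M$ be a $C^1$ triangulation in the sense of Whitehead [Wh], [Mu], with $h^*\omega$ constant on each simplex.

A *realization* of the closed star of an edge is a map of this star to $V$ which is affine on each simplex and pulls $\omega_0$ back to $h^*\omega$. Call the edge *rigid* if every continuous path of realizations stays in one orbit of the affine symplectic group.

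**Proposition 5.3.** *If all edges are rigid, then $M$ is homeomorphic to a flat Fedosov manifold. In particular, its rational Pontryagin classes vanish.*

**Proof.** Let $x$ be a point of a closed edge $e=[v,w]$. The differentials of $h$ at $x$ on the simplices containing $e$ fit together into a map of the star of $e$ to $T_xM$. Trivialize $TM$ symplectically along $h(e)$. As $x$ moves from $v$ to $w$ we obtain a continuous path of realizations.

At a vertex $v$ the differentials define an embedding $d_vh$ of the whole star of $v$ [Mu, §8]. By rigidity, $d_vh$ and $d_wh$ differ on the star of $e$ by an affine symplectic map. The open stars of $v$ and $w$ intersect in the open star of $e$. So the maps $d_vh$ form an atlas on $|K|$ with affine symplectic transition maps.

A flat manifold has zero rational Pontryagin classes, and these classes are topological invariants [No]. $\square$

**Remark 5.4.** In dimension 4 the link of an edge is a 2-sphere, say with $m$ vertices and $3m-6$ edges. Modulo the affine symplectic group, a map of the star has $4(m+2)-14=4m-6$ parameters. The areas of the triangles impose $m+(3m-6)=4m-6$ equations. This count suggests that flexible edges are exceptional. By Proposition 5.3, a triangulation of $\mathbb{CP}^2$ or of a K3 surface in the sense of [B-D] must contain one. We do not know whether such triangulations exist. Theorem 4.2 avoids the difficulty because it asks for no path between the realizations at the two ends of an edge.
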